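\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\sect}[1]{\bigskip\begin{center}{\bf #1}\end{center}}
\newcommand{\stat}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\medskip\noindent{\it Proof.}\ }
\newcommand{\eop}{\hfill$\Box$\medskip}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\begin{document}

\noindent{\small\bf Hamiltonian systems}\\
\noindent{\small\bf Celestial mechanics}

\begin{center}
{\LARGE\bf The real-meromorphic non-integrability of the three-body problem on every level of negative energy}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the three-body problem, planar or spatial, with arbitrary positive masses, and fix both the energy $h$ and the angular momentum $c$. We prove that for $h<0$ every real-meromorphic first integral of the reduced problem on this single level is locally constant. For $c\ne0$ the result is sharp: every level with $h\ge0$ carries a non-constant real-analytic first integral.
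\end{abstract}

\sect{1. Introduction}

Three point masses moving under Newtonian attraction conserve their momentum, angular momentum and energy. Bruns [3] proved that there are no further algebraic integrals, and Poincar\'e [14] excluded integrals which depend analytically on a small mass parameter. Neither theorem applies to transcendental integrals at fixed masses.

Using Ziglin's method [20], Tsygvintsev [17] proved that the reduced planar problem with non-zero angular momentum cannot have two additional integrals which are meromorphic in a complex neighborhood of the parabolic Lagrangian solution; see also Boucher and Weil [2]. He later excluded a single such integral, apart from three values of a mass parameter [18]. Morales-Ruiz and Simon [12] excluded an additional complex meromorphic integral of the planar problem for all masses. Maciejewski, Przybylska and Combot [9] showed that the planar $n$-body problem is not integrable by rational functions even after restriction to one level $(h,c)\ne(0,0)$ of the energy and the angular momentum.

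In all these works the integrals must extend far into the complex domain. The question of real-analytic integrals is raised in the last section of [17]. It is usually approached through symbolic dynamics, which is known under restrictions on the parameters. Alekseev [1] and Moser [13] need a small or zero mass. Moeckel [11] needs a small angular momentum and an open condition on the masses. Guardia, Mart\'\i n, Paradela and Seara [6] need a large angular momentum and masses which are not all equal.

Here we answer the question on each level of negative energy separately. {\it For all positive masses, all $h<0$ and all $c$, the reduced three-body problem, planar or spatial, has no non-constant real-meromorphic first integral on any connected component of the level $(h,c)$} (Theorem 6.4). The integral need not be defined on neighboring levels. For $c\neq0$, the case studied in [17], a level has a non-trivial integral if and only if $h\ge0$ (Theorem 6.5).

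We use motions in which one body makes a long excursion away from a binary and returns. An integral which is analytic at the start and at the end of such excursions extends, by a theorem on separately holomorphic functions, to a large complex domain. This domain contains complex orbits on which the third body escapes in both directions of time. We show that the integral commutes with the two limit values $I^\pm$ of the action of the binary. On the other hand, $I^\pm$ can be continued analytically, within the same level, to a region where they can be computed. There their Poisson brackets supply a full system of coordinates, so the integral is constant.

The study of nearly parabolic excursions goes back to [1,10,13]. The maps of Section 4 are wave operators in the sense of classical scattering theory, see [4]. The comparison of the two ends of a complex orbit resembles Lazutkin's treatment of exponentially small splitting [8], which is applied to three bodies in [6]. However, we need neither homoclinic orbits nor splitting asymptotics.

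Section 2 describes the reduced problem near infinity. In Section 3 we parametrize the complex Keplerian motion of the distant body, and in Section 4 we construct asymptotic coordinates. The brackets of $I^\pm$ are studied in Section 5. Section 6 contains the main theorems, and Section 7 discusses their scope.

\sect{2. The reduced problem near infinity}

Let the gravitational constant and $m_1+m_2+m_3$ be equal to $1$. Put $m_0=m_1+m_2$, $\sigma_i=m_i/m_0$, and introduce the Jacobi vectors $x=q_2-q_1$, $X=q_3-\sigma_1q_1-\sigma_2q_2$. Let $r=|X|$ and $\chi=x\cdot X/r$. After division by $m_0m_3$, the energy and the angular momentum are
$$
H=\mu\Big(\frac{|\dot x|^2}2-\frac{m_0}{|x|}\Big)+\frac{|\dot X|^2}2-\frac1r+W,\qquad C=\mu\,x\times\dot x+X\times\dot X ,
$$
where $\mu=\sigma_1\sigma_2/m_3$ and
$$
W=\frac1r-\frac{\sigma_1}{|X+\sigma_2x|}-\frac{\sigma_2}{|X-\sigma_1x|}
=-\sigma_1\sigma_2\frac{3\chi^2-|x|^2}{2r^3}+O(r^{-4}). \leqno(2.1)
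$$
The product $rW$ is a holomorphic function of $\chi/r$ and $|x|^2/r^2$ near the origin.

Motions with $C=0$ are planar. In the spatial problem we therefore suppose $c\ne0$, and we also write $c$ for the length of this vector. Take the level $\{H=h,\ C=c\}$, remove its critical points (the relative equilibria), and pass to the quotient by the rotations which fix $c$. We obtain a real-analytic manifold $\cM_{h,c}$, of dimension $5$ in the planar problem and $7$ in the spatial one.

\stat{Definition 2.1} A function on a real-analytic manifold is {\it real-meromorphic} if it is locally a quotient of two real-analytic functions. It is a {\it first integral} if its derivative along the flow vanishes.

\medskip
Until Theorem 6.5 we assume $h<0$. We describe the binary by Delaunay variables $(l,L,g,G)$, $0<G<L$. Its energy is $-b/(2L^2)$ with $b=\mu^3m_0^2$, its semi-major axis is $a=L^2/(\mu^2m_0)$, and its eccentricity is $\varepsilon=\sqrt{1-G^2/L^2}$. In its own plane
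$$
x_1+ix_2=ae^{ig}z,\quad z=\cos\xi-\varepsilon+i\sqrt{1-\varepsilon^2}\,\sin\xi,\quad l=\xi-\varepsilon\sin\xi. \leqno(2.2)
$$
Let $p=\dot r$ and let $\Gamma$ be the angular momentum of $X$. Then
$$
H=-\frac b{2L^2}+E+W,\qquad E=\frac{p^2}2-\frac1r+\frac{\Gamma^2}{2r^2}.
$$
In the plane we measure $g$ from the direction of $X$. Thus $\chi=x_1$ and $\Gamma=c-G$, and we put $\gamma=g$, $J=G$. In space we use Jacobi's elimination of the nodes [19]. The angle $g$ and the polar angle $\theta$ of $X$ are measured from the intersection of the two orbital planes, so that
$$
\chi=x_1\cos\theta+x_2\sin\theta\;\frac{c^2-G^2-\Gamma^2}{2G\Gamma}, \leqno(2.3)
$$
and we put $\gamma=(g,\theta)$, $J=(G,\Gamma)$. In both cases the reduced symplectic form is $dl\wedge dL+dr\wedge dp+d\gamma\wedge dJ$, and the gradient $\Gamma_J=\partial\Gamma/\partial J$ is constant. For $\gamma$, $J$ and other tuples of coordinates we use the maximum norm.

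Put
$$
I=I(E)=-\sqrt{\frac b{2(E-h)}},\qquad n=-\frac b{I^3},\qquad\hbox{so that}\quad \frac{dI}{dE}=\frac1n .
$$
The equation $H=h$ reads $-L=I(E+W)$. For large $r$ the implicit function theorem solves it in the form
$$
-L=K=I+\tilde K,\qquad \tilde K=\frac1n\,W\big|_{L=-I}+O(r^{-6}). \leqno(2.4)
$$
Taking $l$ as the time [19], we obtain a $2\pi$-periodic system with Hamiltonian $K$ in the variables $(r,p,\gamma,J)$. {\it The time $l$ of this system will always be real.} Its period map on the section $l=0$ is denoted by $P$. The system is reversed by
$$
\cR:(l,r,p,\gamma,J)\mapsto(-l,r,-p,-\gamma,J).
$$

Fix a real $J_0$ with $0<G_0<-I(0)$ and, in space, $|G_0-\Gamma_0|<c<G_0+\Gamma_0$. For small $E_0,d$ and large $r_0$, the function $r^3\tilde K$ is bounded and holomorphic in $(E,\gamma,J,1/r)$ when $|E|<E_0$, $|\Im\gamma|<3$, $|J-J_0|<d$, $|r|>r_0$. The real set
$$
\cN=\{r>r_0,\ |E|<E_0,\ |J-J_0|<d\}, \leqno(2.5)
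$$
with $L$ given by (2.4), is open in $\cM_{h,c}$ and invariant under $\cR$. It is connected, because its parts $p>0$ and $p<0$ meet at large $r$.

\stat{Proposition 2.2} {\it Every connected component of $\cM_{h,c}$ contains a set (2.5), for a suitable numbering of the bodies.}

\pf Let $-U$ be the potential energy, $\cI=\mu|x|^2+r^2$, and let $T_c$ be the least kinetic energy of a given configuration with angular momentum $c$. In space we consider only non-collinear configurations. Over the open set $\{T_c<U+h\}$ the level is a bundle of two-spheres without critical points. The rest of the level has smaller dimension, so every component meets this bundle.

In the plane $T_c=c^2/(2\cI)$. The ray through a point of the sphere $\cI=1$ meets $\{T_c<U+h\}$ in an interval, which is non-empty exactly when $U>|c|\sqrt{-2h}$ at that point. The spherical Laplacian of $U$ equals $\Delta U+U>0$, so $U$ has no local maximum on the sphere. Hence $U$ is unbounded on each component of $\{U>|c|\sqrt{-2h}\}$. Such a component therefore contains a punctured tubular neighborhood of a circle of binary collisions. The points of the corresponding set $\cN$ with $r$ large and $p\ne0$ lie over this neighborhood.

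In space we can turn the triangle, without increasing $T_c$, until it is orthogonal to $c$, since its normal is the axis of greatest inertia. So the component contains a component of the planar level, and hence a planar set (2.5). Take a point of this set with $E=0$ and $r$ large, and let $J_0$ be the value of $J$ at a nearby non-planar point. The constants $r_0,E_0$ can be chosen independently of the inclination. The corresponding spatial set (2.5) therefore meets the component, and so lies in it. \eop

\sect{3. A parametrization of the nearly parabolic motions}

For small $E<0$ put $e=\sqrt{1+2E\Gamma^2}$. Between two passages through the pericenter, the Keplerian motion with Hamiltonian $E$ is given by
$$
\begin{gathered}
M=(-2E)^{3/2}\tau=\eta-e\sin\eta,\qquad r=\frac{1-e\cos\eta}{-2E},\qquad p=\frac{\partial r}{\partial\tau},\\
\tan\frac\nu2=-\frac{\Gamma\sqrt{-2E}}{1+e}\cot\frac\eta2,\qquad 0<\eta<2\pi .
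\end{gathered} \leqno(3.1)
$$
Here $\tau$ is the time since the pericenter, and $\nu$ is the polar angle counted from the apocenter. Put
$$
\varphi=n\tau,\qquad\omega=\gamma-\nu\,\Gamma_J,\qquad Z=(\varphi,I,\omega,J).
$$
The generating function $\int p\,dr$ shows that the symplectic form is $d\varphi\wedge dI+d\omega\wedge dJ$. The flow of $I$ is $Z\mapsto Z+l:=(\varphi+l,I,\omega,J)$. We also use
$$
\Theta=2\pi n(-2E)^{-3/2},\qquad\psi=\Theta-\varphi,\qquad\hbox{so that}\quad M=2\pi\varphi/\Theta .
$$
Thus $\varphi$ is the phase gained by the binary since the last pericenter of the third body, and $\psi$ is the phase still to be gained before the next one. The map $\cR$ exchanges $\varphi$ and $\psi$, and changes the sign of $\omega$.

Since $\Theta^{-2/3}$ is a local coordinate at $E=0$, we may replace $E$ by $\Theta$ in the region where $|\Theta|$ is large and $|\arg\Theta|<3\pi/2$. We set $\arg M=\arg\varphi-\arg\Theta$.

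\stat{Lemma 3.1} {\it The solution $\eta_0(M)$ of $M=\eta-\sin\eta$ with $\eta_0(\pi)=\pi$ is holomorphic in the plane cut along the two vertical rays going down from $0$ and $2\pi$. There $\cos\eta_0\ne1$. Moreover, $\eta_0\sim(6M)^{1/3}$ as $M\to0$, and $e^{-i\eta_0}\sim2iM$ as $M\to\infty$ outside the half-strip $\Pi=\{0\le\Re M\le2\pi,\ \Im M\le0\}$.}

\pf The function $\eta-\sin\eta$ maps the boundary of $\{0<\Re\eta<2\pi,\ \Im\eta>0\}$ bijectively onto $\partial\Pi$. It is equivalent to $e^{-i\eta}/(2i)$ as $\Im\eta\to+\infty$. By the argument principle it maps this half-strip conformally onto $\mathbb C\setminus\Pi$. Reflection in the interval $(0,2\pi)$ extends the inverse to the interior of $\Pi$. The remaining assertions follow at once. \eop

We fix $\alpha=10^{-3}$ and $\beta=10^{-4}$. The next definition involves small constants $u,E_1$ and a large constant $R$, which will be chosen in Lemmas 3.3 and 4.1.

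\stat{Definition 3.2} A complex point $Z$ is {\it admissible} if $\Re\varphi\ge0$, $|\varphi|\ge R$, $|E|\le E_1$, $|\Im\omega|\le1$, $|J-J_0|\le d/2$, and at least one of the following holds:

\smallskip
(A) $|E|\,|\varphi|^{2/3}\le u$;

(B) $|\arg\Theta|\le5\pi/4$, $-\pi/4\le\arg M\le5\pi/4$, and the distance from $M$ to the ray $2\pi-i[0,\infty)$ is at least $\beta|M|$.

\smallskip\noindent
For $k\in\mathbb N\cup\{\infty\}$, the point $Z$ is {\it $k$-admissible} if $Z+l$ is admissible for all real $l$ with $0\le l\le2\pi k$.

\stat{Lemma 3.3} {\it For suitable $u,E_1,R$ and $\kappa>0$, the functions $r,p,\nu$ continue holomorphically to the polydisc
$$
|\varphi'-\varphi|<\kappa|\varphi|,\quad|I'-I|<\kappa|\varphi|^{-2/3},\quad|\omega'-\omega|<\kappa,\quad|J'-J|<\kappa
$$
about every admissible point. There $|r|\ge\kappa|\varphi|^{2/3}$ and $|\nu|\le1$. Consequently $\tilde K$ is holomorphic in this polydisc, and $\tilde K=O(|\varphi|^{-2})$ uniformly.}

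\pf In case (A) put $\eta=\sqrt{-2E}\,s$. Then (3.1) becomes
$$
\tau=\frac{\Gamma^2s}{1+e}+es^3c_3(Es^2),\qquad r=\frac{\Gamma^2}{1+e}+es^2c_2(Es^2),
$$
where $c_2,c_3$ are entire, $c_2(0)=1/2$ and $c_3(0)=1/6$. By the implicit function theorem, $s\tau^{-1/3}$ is a holomorphic function of $\Gamma$ and of the small quantities $E$, $\tau^{-2/3}$, $E\tau^{2/3}$, and it is close to $6^{1/3}$. Hence $|r|\asymp|\varphi|^{2/3}$ and $\nu=O(1/s)$. We choose $u$ so that this holds for $|E|\,|\varphi|^{2/3}\le4u$.

If (A) fails, $|M|$ is bounded below. For small $\kappa$ the relative variations of $E$ and $M$ in the polydisc are small, and $e-1=O(E_1)$. We look for $\eta=\eta_0(M)+\eta_1$ with $\eta_1$ small. For bounded $M$ the implicit function theorem applies uniformly, by Lemma 3.1 and compactness. For large $M$ put $w=\exp(i\eta_0)$, which is small. Kepler's equation becomes
$$
2iw\eta_1+\big(e\exp(-i\eta_1)-1\big)-w^2\big(e\exp(i\eta_1)-1\big)=0,
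$$
and the same theorem applies at $w=0$, $e=1$, $\eta_1=0$.

In these two ranges $|1-e\cos\eta|\asymp|M|$ and $\cot(\eta/2)$ is bounded. Thus $|r|\asymp|M/E|\ge{\rm const}\,|\varphi|^{2/3}$ and $\nu=O(|E|^{1/2})$. Where the constructions overlap they agree, since each gives the solution close to $\eta_0(M)$. \eop

As $l$ grows, $M$ moves along a ray in the direction $-\arg\Theta$. This gives three criteria. Let $R$ and $|\Theta|$ be large, let $\varphi,\omega,J$ satisfy the bounds of Definition 3.2, and put $s_0=\pi\tan\alpha$.

\smallskip
(a) If $|\Im\varphi|\le1$ and $\alpha/2\le-\arg\Theta\le\pi+2\alpha$, then $Z$ is $\infty$-admissible.

(b) If $|M-\pi-is|\le s/4$ for some $s\ge s_0$, and $-\alpha/4\le-\arg\Theta\le2\alpha$, then $Z$ is $\infty$-admissible.

(c) If $|\Im\varphi|\le1$, $|\arg\Theta|\le1/5$ and $|M|\le4$, then $Z$ is admissible.

\smallskip\noindent
In (a) the ray stays in the sector $\alpha/4\le\arg M\le\pi+3\alpha$. In (b) it stays above the height $2s/5$ until $\Re M=7$, by which time it has passed the cut. In (c) the point $M$ is at a distance greater than $2$ from the cut.

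\sect{4. The asymptotic coordinates}

For a displacement $Y=(Y_\varphi,Y_I,Y_\omega,Y_J)$ put
$$
\|Y\|_\varphi=\max\big(|Y_\varphi|,\ |\varphi|^{2/3}|Y_I|,\ |Y_\omega|,\ |Y_J|\big).
$$

\stat{Lemma 4.1} {\it Let $R$ be large and let $Z$ be $k$-admissible. The system (2.4) has a solution $(Z+l)+Y(l)$, $0\le l\le2\pi k$, such that $Y(l)\to0$ as $l\to2\pi k$ and
$$
\|Y(l)\|_{\varphi+l}=O(|\varphi+l|^{-1/3}) \leqno(4.1)
$$
uniformly in $Z$ and $k$. It is the only solution with this limit and with $\|Y(l)\|_{\varphi+l}\le\kappa/2$. It depends holomorphically on $Z$.}

\pf Let $\tilde X$ be the Hamiltonian field of $\tilde K$. Apply Cauchy's inequalities in the polydisc of Lemma 3.3. On the ball $\|Y\|_\varphi\le\kappa/2$ about an admissible point, the $I$-component of $\tilde X$ is $O(|\varphi|^{-3})$ and the other components are $O(|\varphi|^{-4/3})$. Their Lipschitz constants for $\|\cdot\|_\varphi$ obey the same bounds. Consider the equation
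$$
Y(l)=-\int_l^{2\pi k}\tilde X\big(l',(Z+l')+Y(l')\big)\,dl' .
$$
Since $\Re\varphi\ge0$, we have $\sqrt2\,|\varphi+l'|\ge|\varphi+l|+l'-l$. So the right side satisfies (4.1), and it is a contraction with constant $O(R^{-1/3})$ on the ball $\sup_l\|Y(l)\|_{\varphi+l}\le\kappa/2$. The iterates are holomorphic in $Z$ and converge uniformly. \eop

Put $\Psi_k(Z)=Z+Y(0)$ and $\Psi=\Psi_\infty$. By uniqueness,
$$
\Psi_k(Z)=P^{-k}(Z+2\pi k)\quad(k<\infty),\qquad P\Psi(Z)=\Psi(Z+2\pi). \leqno(4.2)
$$
The map $\Psi$ is symplectic on every open set of $\infty$-admissible points. Indeed, the pull-back of the symplectic form by $Z\mapsto(Z+l)+Y(l)$ does not depend on $l$, and $Y(l)$ tends to zero together with its derivatives in $Z$.

We call $Z_*$ a {\it parabolic point} if it is real, $E_*=0$, $\varphi_*>R+1$ and $|J_*-J_0|<d/4$. For large $R$ the orbit of $\Psi(Z_*)$ is then a real parabolic escape orbit in $\cN$.

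\stat{Lemma 4.2} {\it Let $Z_*$ be a parabolic point and $\mathcal U$ a complex neighborhood of $\Psi(Z_*)$. There is $\delta>0$ such that $\Psi_k(Z)\in\mathcal U$ whenever $1/\delta\le k\le\infty$, $|Z-Z_*|<\delta$ and $Z$ is $k$-admissible.}

\pf For a large integer $j$ write $\|\cdot\|=\|\cdot\|_{\varphi_*+2\pi j}$. By (A), all points of a ball $\|Z'-Z_*\|<\kappa_1$ are $j$-admissible, with $\kappa_1$ independent of $j$. On this ball $\Psi_j$ is holomorphic and bounded independently of $j$. Hence it is uniformly Lipschitz on the ball of half the radius.

Let $k\ge j$, and let $Y,Y_*$ be the corrections which define $\Psi_k(Z)$ and $\Psi(Z_*)$. The points $Z'=Z+Y(2\pi j)$ and $Z'_*=Z_*+Y_*(2\pi j)$ are at a distance $O(j^{-1/3}+\delta j^{2/3})$ from $Z_*$ in the norm $\|\cdot\|$. Moreover $\Psi_k(Z)=\Psi_j(Z')$ and $\Psi(Z_*)=\Psi_j(Z_*')$. It remains to choose first $j$ large and then $\delta$ small. \eop

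For a complex initial point on the section $l=0$, let $I^\pm$ be the limits of $I$ along its solution as $l\to\pm\infty$, when they exist. Fix real $\omega_*,J_*$ with $|J_*-J_0|<d/4$ and a large number $N$. Consider the points
$$
Z^s:\qquad\Theta=2N,\quad M=\pi+is,\quad\omega=\omega_*,\quad J=J_*\qquad(s\ge s_0). \leqno(4.3)
$$

\stat{Lemma 4.3} {\it For large $N$ the functions $I^+$ and $I^-$ are defined and holomorphic near every $Z^s$, and $I^+=I\circ\Psi^{-1}$ there.}

\pf By (b), $\Psi$ is defined on a ball about $Z^s$ whose radius in the norm $\|\cdot\|_\varphi$ is independent of $s$ and $N$. By (4.1) it differs from the identity by $O(N^{-1/3})$ in this norm. So it has a holomorphic inverse near $Z^s$, and $I^+=I\circ\Psi^{-1}$ by construction.

Let $\iota$ be the composition of $\cR$ with complex conjugation. It reverses the time on solutions. It sends $Z^s$ to the point (4.3) with $-\omega_*$ in place of $\omega_*$. Hence $I^-=\overline{I^+\circ\iota}$ is also holomorphic near $Z^s$. \eop

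\sect{5. The Poisson brackets of $I^+$ and $I^-$}

Put $f_0=I^+-I^-$ and $f_{m+1}=\{f_m,I^+\}$.

\stat{Proposition 5.1} {\it The differentials of $I^+,f_0,f_1,\dots$ span the cotangent space of the section $l=0$ on a dense subset of a neighborhood of $Z^{s_0}$.}

\pf Suppose not. Then all Jacobian determinants of maximal order formed from these functions vanish identically near $Z^{s_0}$. By Lemma 4.3 they vanish near every $Z^s$. At $Z^s$ we have $\Re\eta=\pi$ and $\Im\eta>0$. Therefore $r$ is real and tends to $+\infty$ with $s$, the number $p$ lies on the negative imaginary axis, and $\gamma$ remains bounded. The value $E=E_N$ does not depend on $s$, and $h<E_N<0$.

\medskip
{\it Step 1. Continuation to a wide binary.} Put $p_0=-i\sqrt{-2h}$ and introduce, for $\lambda>0$, the variables
$$
L=\frac{L'}\lambda,\quad G=\frac{G'}\lambda,\quad\Gamma=\frac{\Gamma'}{\lambda^2},\quad\theta=\lambda\theta',\quad r=\frac{r'}{\lambda^3},\quad p=p_0+\lambda^2p' .
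$$
The angles $l,g$ are unchanged. In the plane there is no $\theta$, and $\Gamma'=\lambda^2c-\lambda G'$. The symplectic form is $\lambda^{-1}$ times the standard form in the new variables, so the new Hamiltonian is $K'=\lambda K$. We have $x=x'/\lambda^2$, $E=h+\lambda^2E'$ and $I=I'/\lambda$, where
$$
E'=p_0p'+\frac{\lambda^2p'^2}2-\frac\lambda{r'}+\frac{\Gamma'^2}{2r'^2},\qquad I'=-\sqrt{\frac b{2E'}} .
$$
In the plane $\chi'=\lambda^2\chi$ equals $x_1'$. In space, by (2.3),
$$
\chi'=x_1'\cos\lambda\theta'+x_2'\,\frac{\sin\lambda\theta'}\lambda\;\frac{\lambda^4c^2-\lambda^2G'^2-\Gamma'^2}{2G'\Gamma'} ,
$$
which is holomorphic at $\lambda=0$. With $n'=-b/I'^3$, formulas (2.1) and (2.4) now give
$$
K'=I'+\frac{\lambda^3}{r'^3}K_1,\qquad K_1\big|_{\lambda=0}=-\frac{\sigma_1\sigma_2}{2n'}\big(3\chi'^2-|x'|^2\big). \leqno(5.1)
$$

For $\lambda=\lambda_0:=-1/I(E_N)$ the points $Z^s$ have $E'=b/2$ and a fixed real value $J'_*$ of $J'$, with $0<G'<1$. The function $K_1$ is holomorphic in $(\lambda,E',\gamma',J',1/r')$ for $\lambda$ near $[0,\lambda_0]$, $(E',J')$ near $(b/2,J'_*)$, $\gamma'$ in any given bounded set, and $|r'|$ large. In this region $(r',E',\gamma',J')$ are coordinates, with
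$$
p=-i\big(-2h-2\lambda^2E'-2\lambda^3/r'+\lambda^2\Gamma'^2/r'^2\big)^{1/2}.
$$
Note that $-2h-\lambda^2b\ge-2E_N>0$ on $[0,\lambda_0]$. The equations of motion have the form
$$
\frac{dr'}{dl}=\frac p{n'}+O(r'^{-3}),\qquad\frac{dE'}{dl}=O(\lambda^3r'^{-4}),\qquad\frac{d(\gamma',J')}{dl}=O(r'^{-2}).
$$
If the region is small enough, $dr'/dl$ is bounded away from zero and lies in a narrow sector about the negative imaginary axis. A solution starting near a large positive value $r_1$ of $r'$ therefore satisfies $|r'(l)|\ge{\rm const}\,(r_1+|l|)$ as long as it stays in the region. The total variation of the other variables is then $O(1/r_1)$, so the solution stays in the region for all real $l$.

Fix a large $s$. We have shown that the limits $I'^\pm=\lambda I^\pm$ are holomorphic in $\lambda$ near $[0,\lambda_0]$ and in the initial point, which ranges over a fixed polydisc about the primed coordinates of $Z^s$. For $\lambda$ near $\lambda_0$ we have merely changed variables near $Z^s$, so the Jacobians vanish identically. By analyticity they vanish for all $\lambda$.

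\medskip
{\it Step 2. The limit $\lambda\to0$.} We omit the primes. At $\lambda=0$ put $\zeta=nr/p_0$, so that $\Im\zeta>0$, and let $t=\zeta+l$. Along the flow of $I$ the quantities $I,J,g$ are constant, and
$$
r(l)=\frac{p_0t}n,\qquad\theta(l)=\theta_\infty-\frac{n\Gamma}{p_0^2t}.
$$
Hence $\chi=x_1+(y+v/t)x_2$, where
$$
y=-\frac{\Gamma\theta_\infty}{2G},\quad v=\frac{n\Gamma^2}{2Gp_0^2}\quad\hbox{in space},\qquad y=v=0\quad\hbox{in the plane}.
$$
As local coordinates we take $(I,\zeta,\varepsilon,g)$ in the plane and $(I,\zeta,\varepsilon,g,y,v)$ in space. Then $\{\cdot,I\}=\partial_\zeta$. Put
$$
q(l,y)=\frac{3(x_1+yx_2)^2-x_1^2-x_2^2}{a^2};
$$
this function also depends on $\varepsilon$ and $g$. Integrating $dI/dl=\{I,K\}$ and using (5.1), we obtain $I^\pm=I+O(\lambda^3)$ and
$$
f_m=-\lambda^3\big(\partial_\zeta^{m+1}V+O(\lambda)\big),\qquad V=V_0(I)\int_{-\infty}^\infty q\Big(l,y+\frac vt\Big)\frac{dl}{t^3},
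$$
where $V_0(I)\ne0$. So the differentials of $I$ and of the functions $\partial_\zeta^mV$, $m\ge1$, span the cotangent space at no point of the polydisc.

Let $q_j$ be the coefficient of $e^{-ijl}$ in the Fourier series of $q(l,y)$. The residue theorem gives
$$
V=\pi iV_0\sum_{j\ge1}j^2u_j,\qquad u_j=e^{ij\zeta}\Big(q_j-\frac{ijv}3\partial_yq_j-\frac{j^2v^2}{24}\partial_y^2q_j\Big).
$$
A tangent vector which annihilates $I$ and all $\partial_\zeta^mV$, $m\geq1$, annihilates every $u_j$, by the uniqueness of Fourier coefficients. Thus the family $(u_j)$ has rank less than $3$ in the variables $(\zeta,\varepsilon,g)$ in the plane, and less than $5$ in $(\zeta,\varepsilon,g,y,v)$ in space. The $u_j$ are entire in $\zeta,g,y,v$. So, for some real $\varepsilon\in(0,1)$, the rank is deficient at all complex values of the other variables.

\medskip
{\it Step 3. The rank is maximal.} Take $v=0$. A vector $(\delta\zeta,\delta\varepsilon,\delta g,\delta y,\delta v)$ annihilates all $u_j$ exactly when
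$$
\Phi=-\delta\zeta\,\partial_lq+\delta\varepsilon\,\partial_\varepsilon q+\delta g\,\partial_gq+\delta y\,\partial_yq+\tfrac13\delta v\,\partial_l\partial_yq
$$
has a Fourier series of the form $\sum_{k\ge0}\Phi_ke^{ikl}$. We claim that $\Phi$ is then constant. Put $\rho=1-\varepsilon\cos\xi$. Since $\partial_l\xi=1/\rho$ and $\partial_\varepsilon\xi=\sin\xi/\rho$, the function $\Phi$ is rational in $e^{i\xi}$. Continue its Fourier expansion along the ray $\xi=\pi+i\sigma$, $\sigma\ge0$, on which $l=\pi+i(\sigma+\varepsilon\sinh\sigma)$. We get $\Phi-\Phi_0=O(\exp(-\varepsilon\sinh\sigma))$. A rational function of $e^{-\sigma}$ with this decay is zero, which proves the claim.

Let $\bar z$ be the holomorphic function obtained from $z$ in (2.2) by replacing $i$ with $-i$. Then $z\bar z=\rho^2$. The function $\rho$ has two simple zeros $\pm\xi_0$ modulo $2\pi$, and $\sin\xi_0\ne0$. At one of them $z=0$ and $\partial_\xi\bar z^2\ne0$. At the other $\bar z=0$ and $\partial_\xi z^2\ne0$.

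In the plane $\delta y=\delta v=0$ and
$$
q=\tfrac34(e^{2ig}z^2+e^{-2ig}\bar z^2)+\tfrac12\rho^2,
$$
so $\partial_\xi q\ne0$ at $\pm\xi_0$. Up to an entire function of $\xi$, $\Phi$ equals $(\delta\varepsilon\sin\xi-\delta\zeta)\,\partial_\xi q/\rho$. The absence of poles gives $\delta\zeta=\delta\varepsilon=0$. As $\partial_gq$ is not constant, also $\delta g=0$. The rank is $3$.

In space take $y=-i$ and put $w=e^{-2ig}$. Then
$$
q=3w\bar z^2-\rho^2,\qquad\partial_gq=-6iw\bar z^2,\qquad\partial_yq=3i(w\bar z^2-\rho^2).
$$
The five functions which occur in $\Phi$ have the same linear span as
$$
\partial_l\bar z^2,\qquad\bar z^2,\qquad\rho^2,\qquad\partial_l\rho^2,\qquad\partial_\varepsilon\rho^2-3w\,\partial_\varepsilon\bar z^2 .
$$
At $w=0$ the latter are linearly independent modulo constants. Indeed, only the first has a pole. The coefficients of $e^{2i\xi}$ and $e^{-2i\xi}$ are different in $\bar z^2$, whereas they are equal and non-zero in $\rho^2$. The last two functions are $2\varepsilon\sin\xi$ and $2\varepsilon-2\cos\xi$. Independence persists for small $w\ne0$, so there the rank is $5$.

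In both cases we have contradicted Step 2. \eop

\sect{6. Nonexistence of real-meromorphic first integrals}

\stat{Theorem 6.1} {\it Let the masses be positive, $h<0$, and $c$ arbitrary. Every real-meromorphic first integral on a set $\cN$ of the form (2.5) is constant.}

\pf Let $F$ be such an integral. We keep the same letter for its restriction to the section $l=0$, which is transverse to the flow. The function $F\circ\cR$ is also an integral.

The indeterminacy set of a meromorphic germ has complex codimension at least two. By (4.1) and Cauchy's inequalities, $\Psi$ is an immersion of the hypersurface $E=0$ near the parabolic points. So $\Psi(Z_*)$ is not a point of indeterminacy of $F$ for an open dense set of parabolic points $Z_*$, and the same holds for $F\circ\cR$. The projections of these two sets to the variables $(\omega,J)$ are open and dense. We can therefore choose parabolic points
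$$
Z_*=(\varphi_*,I(0),\omega_*,J_*),\qquad Z_{**}=(\psi_*,I(0),-\omega_*,J_*)
$$
such that $F$ has a definite value, finite or infinite, at $\Psi(Z_*)$, and $F\circ\cR$ has one at $\Psi(Z_{**})$. Replacing $F$ by $1/(F-{\rm const})$, we make both values finite. The two functions are then holomorphic and bounded in complex neighborhoods of the respective points. Let $\delta<1$ be given by Lemma 4.2 for both neighborhoods.

\stat{Lemma 6.2} {\it For every large real $N$ there is a holomorphic function $\hat F$, bounded independently of $N$, on
$$
\mathcal B=\{|\varphi-N|<N/100,\ |\psi-N|<N/100,\ |\omega-\omega_*|<\delta,\ |J-J_*|<\delta\},
$$
such that
$$
\hat F(Z)=F(P^{-k}Z)\quad\hbox{if}\quad Z\in\mathcal B,\quad k\in\mathbb N,\quad|\varphi-\varphi_*-2\pi k|<\delta. \leqno(6.1)
$$
At the real points of these sets $\hat F=F$.}

\medskip
We use the cross theorem of Bernstein and Siciak ([15]; see [7, Chapter 5]) in the following form. Let $D$ be an open disc, and let $A,B\subset D$ be non-empty finite unions of non-degenerate real intervals. Let $h_A$ be the regularized upper envelope of the subharmonic functions which are $\le1$ on $D$ and $\le0$ on $A$, and define $h_B$ likewise. Suppose that $f$ is defined on $(A\times D)\cup(D\times B)$, that $f(\varphi,\cdot)$ is holomorphic for $\varphi\in A$, and that $f(\cdot,\psi)$ is holomorphic for $\psi\in B$. Then $f$ has a unique holomorphic extension to $\{h_A(\varphi)+h_B(\psi)<1\}$, and the extension has the same supremum of the modulus.

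\medskip\noindent{\it Proof of Lemma 6.2.}
Let $D$ be the disc with center $N$ and radius $N_1=N/10$. Let $\varphi,\psi\in D$, and let $\omega,J$ be as in $\mathcal B$. Then $|\arg\Theta|<1/5$, $|M|<4$ and $E=O(N^{-2/3})$. If $|\varphi-\varphi_*-2\pi k|<\delta$, the point $Z-2\pi k$ is $k$-admissible by (c). By (4.2) and Lemma 4.2,
$$
F_1(Z)=F(P^{-k}Z)=F(\Psi_k(Z-2\pi k))
$$
is holomorphic and bounded independently of $N$. For real $Z$ the orbit concerned is real and stays in $\cN$, so $F_1=F$ there.

Apply the same construction to $F\circ\cR$ and compose with $\cR$. We obtain a bounded holomorphic function $F_2$, defined when $\psi$ is within $\delta$ of $\psi_*+2\pi\mathbb Z$, which also equals $F$ at real points.

Let $A$ and $B$ be the sets of real points of $D$ at a distance $\le\delta/2$ from $\varphi_*+2\pi\mathbb Z$ and $\psi_*+2\pi\mathbb Z$, respectively. On $A\times B$ we have $F_1=F_2$ for real $(\omega,J)$, hence for complex $(\omega,J)$ as well. The cross theorem gives a bounded common extension $\hat F$. Extension is linear and preserves the supremum norm. Applying it to the Taylor coefficients in $(\omega,J)$, we see that $\hat F$ is holomorphic in all variables.

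It remains to estimate $h_A$. Put
$$
w=\frac{\sin((\varphi-\varphi_*)/2)}{\sin(\delta/4)},\qquad\mathcal G(\varphi)=\log\big|w+\sqrt{w^2-1}\big|\ge0 .
$$
This is the Green function of $[-1,1]$ evaluated at $w$. It is continuous, vanishes on $A$, is harmonic on $D\setminus A$, and satisfies $0\le\mathcal G(\varphi)-|\Im\varphi|/2\le{\rm const}$. The function
$$
N_1^{-2}\Big(\Re\big[(\varphi-N)^2\big]+4N_1\mathcal G(\varphi)\Big)
$$
is $\ge0$ on $A$ and $\ge1$ on $\partial D$. By the maximum principle it majorizes $h_A$. For $|\varphi-N|<N_1/10$ it is at most $0.21+O(1/N)<1/2$. The same estimate holds for $h_B$, so $\hat F$ is defined on $\mathcal B$. The identity theorem gives (6.1). \eop

\stat{Lemma 6.3} {\it For large $N$ we have $\{\hat F,I^+\}=\{\hat F,I^-\}=0$ near $Z^{s_0}$.}

\pf By (a) and Lemma 4.2, the function $f=F\circ\Psi$ is holomorphic and bounded when $\varphi,\omega,J$ are within $\delta$ of $\varphi_*,\omega_*,J_*$, $|\Theta|$ is large, and $\alpha/2<-\arg\Theta<\pi+2\alpha$.

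Consider the connected open set $\mathcal O$ given by
$$
\begin{gathered}
|M-\pi-is_0|<s_0/4,\qquad-\alpha/4<-\arg\Theta<2\alpha,\qquad\big||\Theta|-2N\big|<2\alpha N,\\
|\omega-\omega_*|<\delta/2,\qquad|J-J_*|<\delta/2 .
\end{gathered}
$$
On $\mathcal O$ both $\varphi$ and $\psi$ are within $5\alpha N=N/200$ of $N$. By (b) and (4.1), $\Psi$ maps $\mathcal O$ into $\mathcal B$. Thus $\hat f=\hat F\circ\Psi$ is holomorphic on $\mathcal O$ and bounded independently of $N$. By (4.1), (4.2) and (6.1),
$$
\hat f(Z)=f(Z-2\pi k)\quad\hbox{if}\quad Z\in\mathcal O,\quad|\varphi-\varphi_*-2\pi k|<\frac\delta2,\quad-\arg\Theta>\frac\alpha2. \leqno(6.2)
$$

Fix $\omega,J$ and take $\Theta=2Ne^{-i\alpha}$. The corresponding slice of $\mathcal O$ is a disc in the $\varphi$-plane, with the real center $N/\cos\alpha$ and with radius greater than $\alpha N/4$. By (6.2) and the identity theorem, $\hat f$ is $2\pi$-periodic on this disc. It therefore extends to a periodic function on the strip $|\Im\varphi|\le\alpha N/5$, with the same bound. Estimating its Fourier coefficients, we find $\partial_\varphi\hat f=O(e^{-\alpha N/5})$ on the real axis.

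Since $N$ is an arbitrary large number, it follows that for real $\varphi$ with $|\varphi-\varphi_*|<\delta/2$,
$$
\partial_\varphi f=O(e^{-\alpha|\Theta|/10})\quad\hbox{on the ray}\quad\arg\Theta=-\alpha. \leqno(6.3)
$$
On the other hand, $\partial_\varphi f$ is a bounded holomorphic function of $\Theta$ on the set $\alpha\le-\arg\Theta\le\pi+\alpha$, $|\Theta|\ge{\rm const}$. This is a half-plane with a half-disc removed. The Joukowski map, which is asymptotically linear, takes it onto a half-plane.

If a bounded holomorphic function $\phi$ in the upper half-plane is not identically zero, then $\int_{\mathbb R}\log|\phi(t)|\,(1+t^2)^{-1}dt>-\infty$ [5, Chapter II]. The decay (6.3) along a boundary ray makes this integral diverge. Hence $\partial_\varphi f$ vanishes identically.

By (6.2), $\partial_\varphi\hat f=0$ on an open subset of $\mathcal O$, and so on all of $\mathcal O$. This means that $\{\hat F\circ\Psi,I\}=0$. Since $\Psi$ is symplectic, Lemma 4.3 gives $\{\hat F,I^+\}=0$ near $Z^{s_0}$.

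Finally, apply this result to the integral $F\circ\cR$, with $Z_*$ and $Z_{**}$ exchanged. Its extension is $\overline{\hat F\circ\iota}$. As $I^-=\overline{I^+\circ\iota}$, we obtain $\{\hat F,I^-\}=0$ near $Z^{s_0}$. \eop

We can now finish the proof of Theorem 6.1. By Lemma 6.3 and the Jacobi identity, the Hamiltonian field of $\hat F$ annihilates $I^+$ and all the $f_m$. By Proposition 5.1 this field vanishes near $Z^{s_0}$, so $\hat F$ is constant on $\mathcal B$. Hence $F$ is constant on a real open subset of the section, and then on an open subset of $\cN$. Since $\cN$ is connected, $F$ is constant. \eop

Together with Proposition 2.2 and the identity theorem, this gives the main result.

\stat{Theorem 6.4} {\it Consider the planar or spatial three-body problem with arbitrary positive masses. For every $h<0$ and every $c$, each real-meromorphic first integral on a connected component of $\cM_{h,c}$ is constant.}

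\medskip
The assumption on the energy is necessary.

\stat{Theorem 6.5} {\it Let $c\ne0$. The level $\cM_{h,c}$ has a real-meromorphic first integral which is not locally constant if and only if $h\ge0$. In that case the integral can be chosen real-analytic.}

\pf It remains to treat $h\ge0$. We use the theory of Sundman and Levi-Civita [16, Chapter I]. For $c\ne0$ all singularities are binary collisions, and they do not accumulate in finite time. They can be added to the level so as to form an analytic manifold, on which the flow is analytic in the time $s$ defined by $dt=ds/U$. The functions $\cI$ and $\dot\cI$ are analytic on this manifold. The Lagrange--Jacobi identity gives
$$
\ddot\cI=4h+2U>0,\qquad \frac{d\dot\cI}{ds}=2+\frac{4h}U\ge2 .
$$
If $\dot\cI$ were negative for all $t\ge0$, then $\cI$ would be bounded and $U$ would have a positive lower bound. This would force $\dot\cI\to+\infty$, a contradiction. The same argument applies in the past.

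So every regularized orbit meets the hypersurface $\dot\cI=0$ exactly once, and transversally. The value of $\cI$ at this point is an analytic first integral, invariant under rotations. On the hypersurface it coincides with $\cI$. For $h\ge0$, every sufficiently large dilation of a fixed triangle satisfies $T_c<U+h$, and so admits velocities with $H=h$, $C=c$, $\dot\cI=0$. Hence the integral takes all large values and is not locally constant. \eop

\sect{7. Final remarks}

Suppose that $F$ is a first integral which is real-meromorphic on the whole reduced phase space with a given $c$. It restricts to a real-meromorphic function on almost every energy level. Theorem 6.4 gives $dF\wedge dH=0$ for $H<0$, and then everywhere by analytic continuation. In particular, this applies to the real and imaginary parts of any complex meromorphic function of the reduced coordinates, momenta and mutual distances which is an integral. We make no assertion about integrals defined only near the complex Lagrangian curve, which is the local setting of [17,18].

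Theorem 6.1 is local at infinity: in (2.5) the number $r_0$ may be arbitrarily large, and $E_0,d$ arbitrarily small. No information is used about the motion while the three bodies are close together. This is why there are no exceptional masses and no exceptional negative-energy levels.

The parabolic Lagrangian solution with $c\ne0$ lies on the level $h=0$. By Theorem 6.5 this level has a non-constant real-analytic integral, although it is not integrable in the rational sense of [9]. So a real argument near that solution, such as the one proposed in [17], must use neighboring orbits of negative energy if it is to exclude every additional integral.

The levels with $c=0$ and $h\ge0$ are the only ones not decided by Theorems 6.4 and 6.5. They contain no long excursions which return, and triple collisions prevent the construction used in Theorem 6.5. We leave this case open.

\sect{References}

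\noindent[1] V.M. Alekseev, {\it Quasirandom dynamical systems I, II, III}, Math. USSR Sbornik 5, 6, 7 (1968--1969).

\noindent[2] D. Boucher, J.-A. Weil, {\it Application of J.-J. Morales and J.-P. Ramis' theorem to test the non-complete integrability of the planar three-body problem}, IRMA Lect. Math. Theor. Phys. 3, 163--177 (2003).

\noindent[3] H. Bruns, {\it \"Uber die Integrale des Vielk\"orper-Problems}, Acta Math. 11, 25--96 (1887).

\noindent[4] J. F\'ejoz, A. Knauf, R. Montgomery, {\it Classical $n$-body scattering with long-range potentials}, arXiv:2103.13717 (2021).

\noindent[5] J.B. Garnett, {\it Bounded Analytic Functions}, Academic Press (1981).

\noindent[6] M. Guardia, P. Mart\'\i n, J. Paradela, T.M. Seara, {\it Hyperbolic dynamics and oscillatory motions in the 3 body problem}, arXiv:2207.14351 (2022).

\noindent[7] M. Jarnicki, P. Pflug, {\it Separately Analytic Functions}, European Mathematical Society (2011).

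\noindent[8] V.F. Lazutkin, {\it Splitting of separatrices for the Chirikov standard map}, J. Math. Sci. 128, 2687--2705 (2005); Russian original (1984).

\noindent[9] A.J. Maciejewski, M. Przybylska, T. Combot, {\it Non-integrability of the $n$-body problem}, arXiv:2502.01426 (2025).

\noindent[10] R. McGehee, {\it A stable manifold theorem for degenerate fixed points with applications to celestial mechanics}, J. Differential Equations 14, 70--88 (1973).

\noindent[11] R. Moeckel, {\it Chaotic dynamics near triple collision}, Arch. Rational Mech. Anal. 107, 37--69 (1989).

\noindent[12] J.J. Morales-Ruiz, S. Simon, {\it On the meromorphic non-integrability of some $N$-body problems}, Discrete Contin. Dyn. Syst. 24, 1225--1273 (2009).

\noindent[13] J. Moser, {\it Stable and Random Motions in Dynamical Systems}, Princeton University Press (1973).

\noindent[14] H. Poincar\'e, {\it Les m\'ethodes nouvelles de la m\'ecanique c\'eleste}, vol. 1, Gauthier-Villars (1892).

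\noindent[15] J. Siciak, {\it Separately analytic functions and envelopes of holomorphy of some lower dimensional subsets of $\mathbb C^n$}, Ann. Polon. Math. 22, 145--171 (1969).

\noindent[16] C.L. Siegel, J.K. Moser, {\it Lectures on Celestial Mechanics}, Springer (1971).

\noindent[17] A. Tsygvintsev, {\it The meromorphic non-integrability of the three-body problem}, J. reine angew. Math. 537, 127--149 (2001); arXiv:math/0009218.

\noindent[18] A. Tsygvintsev, {\it On some exceptional cases in the integrability of the three-body problem}, Celestial Mech. Dynam. Astronom. 99, 23--29 (2007).

\noindent[19] E.T. Whittaker, {\it A Treatise on the Analytical Dynamics of Particles and Rigid Bodies}, 4th ed., Cambridge University Press (1937).

\noindent[20] S.L. Ziglin, {\it Branching of solutions and nonexistence of first integrals in Hamiltonian mechanics I}, Funct. Anal. Appl. 16, 181--189 (1982).

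\end{document}
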